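\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\GR{\Gamma_{\R}}
\def\re{\mathop{\rm Re}\nolimits}
\def\fa{\mathfrak{a}}
\def\fg{\mathfrak{g}}
\def\fh{\mathfrak{h}}
\def\fk{\mathfrak{k}}
\def\fl{\mathfrak{l}}
\def\fn{\mathfrak{n}}
\def\fp{\mathfrak{p}}
\def\fq{\mathfrak{q}}
\def\fs{\mathfrak{s}}
\def\ft{\mathfrak{t}}
\def\cC{\mathcal{C}}
\def\cL{\mathcal{L}}
\def\cP{\mathcal{P}}
\def\cT{\mathcal{T}}

\begin{document}

\title{Mellin transforms and the unramified Plancherel formula\\ for real spherical varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
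Let $X=G/H$ be an affine spherical variety for a split real reductive group $G$, with a single open real Borel orbit, and let $K$ be a maximal compact subgroup of $G(\R)$ adapted to $H$. We evaluate the Mellin transform of the Borel eigenfunctions of $X$, taken over the $K$-orbit of the base point, as an explicit quotient of gamma functions. The proof rests on a Weyl-invariant recurrence relation for the $K$-invariant functions on $X$.

From this evaluation, we deduce the Plancherel formula for $L^2(X(\R))^K$. The spectrum is purely continuous and of multiplicity one, and the Plancherel density is a quotient of archimedean $L$-factors. This is the real counterpart of the formula found by Sakellaridis over $p$-adic fields.
\end{abstract}

\section{Introduction; notation and standard facts}

Sakellaridis, in \cite{Sak}, computed the unramified Plancherel measure of an affine spherical variety $X=G/H$, for $G$ split over a $p$-adic field, under certain hypotheses on $X$. If the spherical functions are normalized to equal one at the base point, then the density is a quotient $L_X$ of local $L$-values. According to the conjectures of Sakellaridis and Venkatesh \cite{SV} (see also \cite{BZSV}), such densities supply the Euler factors of the $H$-periods of automorphic forms on $G$.

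Here we solve the corresponding problem at a real place. We assume only that $G$ is split, that $H$ is reductive, and that the Borel subgroup of $G(\R)$ has a single open orbit on $X(\R)$. We show that, for each value $z$ of the spectral parameter, there is exactly one $K$-invariant eigenfunction $\varphi_z$ on $X(\R)$ equal to one at the base point. We then prove (Theorem \ref{planch}) that
\[
\int_{X(\R)}|\psi(x)|^2\,dx=\int_{\re z=0}\biggl|\int_{X(\R)}\psi(x)\varphi_{-z}(x)\,dx\biggr|^2E(z)E(-z)\,dz
\]
for $K$-invariant test functions $\psi$, where $E$ is the explicit quotient of gamma functions \eqref{Edef}. The main step (Theorem \ref{eval}) is the evaluation, in terms of $E$, of a certain Mellin transform $Z(\lambda)$. This transform is the local $H$-period of the $K$-fixed vector in a principal series representation.

For symmetric spaces, such formulas belong to the theory of the $c$-function and of hypergeometric functions for root systems; cf.\ \cite{Hel}, \cite{HS}. Beyond that setting, as far as we know, they have been available only for particular pairs $(G,H)$. Bernstein and Reznikov \cite{BR} evaluated $Z(\lambda)$ for triple products on $PGL(2,\R)$. Ditlevsen and Frahm \cite{DF} did so for $GL(n+1,\R)\times GL(n,\R)$, by reduction to a Rankin--Selberg integral; see also \cite{BLYZ}. Archimedean Rankin--Selberg integrals have in turn been evaluated one family at a time, by Stade \cite{St} and by Ishii and Stade \cite{IS1}, \cite{IS2}. For general real spherical spaces, the structure of the Plancherel decomposition is described in \cite{DKKS}, and its most continuous part in \cite{KS}. In that theory the eigenfunctions are normalized at infinity, and the $L$-factor, which is the ratio of the two normalizations, does not appear.

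Our method is to multiply an eigenfunction by a $K$-invariant polynomial, and to locate the zeros and poles of the coefficients in the resulting recurrence relation. For symmetric spaces, relations of this kind go back to Vretare \cite{Vr}. The vanishing of their coefficients along the boundary of the weight cone is a version of the ``cut-off'' property used by Knop \cite{Kn3}. Weyl translates of a recurrence relation are used in \cite{ST} to study the poles of Mellin transforms of Whittaker functions. The contour shift in Section 5 follows the pattern of Rosenberg \cite{Ro} and Cherednik \cite{Ch}.

We now fix notation. Let $G$ be a connected split reductive group over $\R$, and $H$ a reductive $\R$-subgroup such that $X=G/H$ is spherical. Write $x_0$ for the base point. Choose a Cartan involution $\tau$ of $G$ that preserves $H$ (cf.\ \cite{Mo}). Let $K=G(\R)^\tau$, and let $\fg=\fk\oplus\fp$ be the Cartan decomposition. Let $T$ be a split maximal torus inverted by $\tau$, and $B=TN$ a Borel subgroup, with half-sum of positive roots $\rho_G$. We identify $\fg$ with $\fg^*$ by a $G$- and $\tau$-invariant form $(\ ,\ )$ that is positive on $\fp$ and negative on $\fk$.

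The coordinate ring of $X$ is multiplicity free:
\[
\C[X]=\bigoplus_{\lambda\in\Lambda^+}V_\lambda ,
\]
where $V_\lambda$ is irreducible of highest weight $\lambda$. Let $\Lambda$, $\fa$ and $\cC$ be the lattice, the real vector space and the convex cone generated by $\Lambda^+$; then $\Lambda^+=\Lambda\cap\cC$. Let $\rho$ be the orthogonal projection of $\rho_G$ to $\fa$. Throughout, the variables $\lambda$ and $z$ in $\fa_\C$ are related by
\[
z=\lambda+\rho .
\]
We choose real rational $B$-eigenfunctions $f_\lambda$ of weight $\lambda\in\Lambda$, with $f_{\lambda+\mu}=f_\lambda f_\mu$. On the real points of the open $B$-orbit, we define $|f|^\lambda$ for $\lambda\in\fa_\C$ by extending $\log|f_\lambda|$ linearly.

Our standing hypothesis is:
\begin{center}
(H)\quad $B(\R)$ has only one open orbit on $X(\R)$.
\end{center}
The $f_\lambda$ identify the open $B$-orbit, modulo $N$, with the torus whose character group is $\Lambda$. So (H) says that every homomorphism $\Lambda\to\{\pm1\}$ is evaluation at some element of $T\cap K$. Equivalently, $\Lambda\cap2X^*(T)=2\Lambda$. This holds, in particular, whenever the generic stabilizer of $B$ on $X$ is connected. It implies that $X(\R)=G(\R)x_0=B(\R)Kx_0$.

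\begin{defn}
For $\re\lambda\in\cC$, we put
\[
Z(\lambda)=\int_K|f|^\lambda(kx_0)\,dk,
\]
where $dk$ is the Haar probability measure.
\end{defn}

A \emph{primitive form} will mean a surjective homomorphism $\Lambda\to\Z$, extended linearly to $\fa_\C$. A \emph{facet form} is a primitive form $\theta$ that is nonnegative on $\cC$ and vanishes on a facet of $\cC$. For such a $\theta$, we put
\[
k_\theta=\theta(\rho).
\]
There is always an element of $\Lambda^+$ at which $\theta$ equals one: take such an element of $\Lambda$, and add a large lattice point from the relative interior of the facet.

We will use the following known results.

\medskip
\noindent(F1) \emph{The little Weyl group} \cite{Br}, \cite{Kn1}, \cite{AB}. There is a finite orthogonal reflection group $W$ of $\fa$ attached to $X$, and it preserves $\Lambda$. Let $R$ be its root system, with the roots chosen primitive in $\Lambda$. The elements $\lambda+\mu-\nu$, for $V_\nu\subset V_\lambda V_\mu$, are called \emph{tails}. They generate the cone $\R_{\ge0}\Sigma$, where $\Sigma$ is a basis of $R$. In particular, some positive multiple of each $\gamma\in\Sigma$ is a tail. So $\gamma$ is a nonnegative combination of the simple roots of $G$, the coroot $\gamma^\vee$ is nonnegative on $\cC$, and $(\gamma,\rho)>0$. We call a primitive form a \emph{root form} if it is proportional to a coroot.

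\medskip
\noindent(F2) \emph{Invariant differential operators} \cite{Kn2}. Let $\cP$ be the algebra of $W$-invariant polynomials on $\fa_\C$. There is an isomorphism $P\mapsto D_P$ of $\cP$ onto the algebra of $G$-invariant differential operators on $X$, such that $D_P$ acts on $V_\lambda$ by $P(\lambda+\rho)$. If $P$ is homogeneous, then $D_P$ has order $\deg P$, and its symbol takes the value $P(\lambda)$ on the covectors $df_\lambda/f_\lambda$. This identifies $\cP$ with $\C[T^*X]^G$.

\medskip
\noindent(F3) \emph{The local structure theorem} \cite{BLV}, \cite{Kn1}. For $\kappa\in\Lambda^+$, let $L_\kappa$ be the centralizer of $\kappa$ in $G$, and $U_\kappa$ the unipotent radical of $L_\kappa B$. The \emph{moment} of the covector $df_\kappa/f_\kappa$ at $x$ is the linear form $\xi\mapsto(\xi f_\kappa)(x)/f_\kappa(x)$ on $\fg$. Let $Y_\kappa$ be the set of $x$ at which $f_\kappa\ne0$ and this moment equals $\kappa$. Then $U_\kappa\times Y_\kappa\to\{f_\kappa\neq0\}$ is an isomorphism. So $Y_\kappa$ is a smooth, irreducible, affine $L_\kappa$-variety, with $\C[Y_\kappa]=\C[X]^{U_\kappa}[1/f_\kappa]$. The highest weight vectors of this ring are the $f_\lambda$ with $\lambda\in\Lambda^++\Z\kappa$.

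\medskip
\noindent(F4) \emph{$K$-fixed vectors} \cite[Ch.~IV, Theorem 6.14 and Ch.~V, \S4]{Hel}. The space $V_\lambda^K$ is a line if $\lambda\in2X^*(T)$, and is zero otherwise. In the first case, the average of $f_\lambda$ over $K$ is $c(\lambda)f_\lambda$ plus terms of lower weight. Here
\begin{equation}\label{cdef}
c(\lambda)=c_0\prod_{\alpha>0}\frac{\GR(\alpha^\vee(\lambda+\rho_G))}{\GR(\alpha^\vee(\lambda+\rho_G)+1)},\qquad \GR(s)=\pi^{-s/2}\Gamma(s/2),
\end{equation}
where $\alpha$ runs over the positive roots of $G$, and $c_0$ is such that $c(0)=1$.

\section{A recurrence relation for $K$-invariant functions}

Let $w_0$ be the longest element of $W$. We write $z^*=-w_0z$, and $\ell^*(z)=\ell(z^*)$ for a linear form $\ell$.

\begin{lem}\label{dual}
We have $\cC^*=\cC$ and $\rho^*=\rho$, and $V_{\lambda^*}$ is dual to $V_\lambda$. In particular, if $\theta$ is a facet form, then so is $\theta^*$, and $k_{\theta^*}=k_\theta$.
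\end{lem}

\begin{proof}
Since $H$ is reductive, the dual $V_{\lambda'}$ of $V_\lambda$ also occurs in $\C[X]$. The two are paired by $I(gg')$, where $I\colon\C[X]\to\C$ is the invariant projection onto the constants, given by integration over a compact form of $X$. The transpose of $D_P$ for this pairing is an invariant differential operator, whose symbol is $(-1)^{\deg P}$ times that of $D_P$. Compare the eigenvalues of the two operators on $V_{t\lambda}$ and $V_{t\lambda'}$ as $t\to\infty$. We get $P(\lambda)=P(-\lambda')$ for all homogeneous $P\in\cP$, so $\lambda'\in-W\lambda$. Both $\lambda$ and $\lambda'$ are dominant for $R$, so $\lambda'=\lambda^*$. Finally, $\lambda\mapsto\lambda'$ is the restriction of an isometry of $\ft^*$ fixing $\rho_G$, so it fixes $\rho$.
\end{proof}

Now let $\fq=\fh^\perp$, which is the cotangent space of $X(\R)$ at $x_0$. Let $\fs=\fq\cap\fp$, which is the conormal space of $Kx_0$ there. For $\kappa\in\Lambda^+$, let $M_\kappa$ be the set of points of $Kx_0$ at which $|f_\kappa|$ is largest. This largest value is nonzero, because $X(\R)=B(\R)Kx_0$.

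\begin{lem}\label{restr}
{\rm(a)} Restriction gives an isomorphism $\C[\fq]^H\to\C[\fs]^{K\cap H}$.

\noindent{\rm(b)} The set $M_\kappa$ lies in $Y_\kappa$, and is a single orbit of $K\cap L_\kappa$.
\end{lem}

\begin{proof}
The groups $G^\tau$ and $H^\tau$ are the complexifications of $K$ and $K\cap H$. So (a) concerns the morphism
\[
\pi\colon\fs_\C/\!\!/H^\tau\longrightarrow\fq_\C/\!\!/H=\fa_\C/W .
\]
The source is irreducible and the target is normal. It therefore suffices to show that $\pi$ is dominant, finite, and of degree one.

Let $x\in M_\kappa$, and let $\eta$ be the covector $df_\kappa/f_\kappa$ at $x$. Its moment vanishes on $\fk$ and on $\fn$, and agrees with $\kappa$ on $\ft$. So the moment is $\kappa$, and $x\in Y_\kappa$. Also $\eta$ is conormal to $Kx_0$, so it is $K$-conjugate to an element of $\fs$. By (F2), the image of $\pi$ contains the class of every $\kappa\in\Lambda^+$. Hence $\pi$ is dominant.

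By Kempf and Ness \cite{KN}, an orbit is closed exactly when it contains a minimal vector, that is, a vector orthogonal to the tangent space of its orbit. We use the Hermitian form on $\fg_\C$ defined by $\tau$. For $\xi\in\fs_\C$, the space $[\fh_\C\cap\fp_\C,\xi]$ lies in $\fk_\C$, so it is orthogonal to $\xi$. Hence, if $H^\tau\xi$ is closed, then $H\xi$ is closed. It follows that $\pi^{-1}(0)=\{0\}$. As $\pi$ is homogeneous, it is finite. We note also that every real $\xi\in\fs$ is minimal.

Next let $\kappa$ lie in the interior of $\cC$. We show that the fiber of $\pi$ over $\kappa$ is one point; since such $\kappa$ are Zariski dense, this will prove (a). By the preceding paragraph, any point of this fiber is represented by a covector $\eta'\in G^\tau\fs_\C$ that is $G$-conjugate to $\eta$. We must show that $\eta'\in G^\tau\eta$.

The moments of $\eta$ and $\eta'$ are $G$-conjugate semisimple elements of $\fp_\C$, so they are $G^\tau$-conjugate \cite{KR}. We may therefore suppose that $\eta'=l\eta$ with $l\in L_\kappa$. The involution $[g,\xi]\mapsto[\tau(g),-\tau\xi]$ of $T^*X=G\times^H\fq_\C$ fixes $G^\tau\fs_\C$ pointwise. Applying it to $\eta'$ gives $\tau(l)\eta=l\eta$.

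Since $\kappa$ is interior, every $f_\mu$ is a unit on $Y_\kappa$. So every $\mu\in\Lambda$ is a character of $L_\kappa$, and the $f_\mu$ span $\C[Y_\kappa]$. Evaluating $f_\mu$ at $\tau(l)x=lx$, we find that $\mu(l)=\pm1$ for all $\mu$. By (H), there is a $t\in T\cap K$ with $\mu(t)=\mu(l)$ for all $\mu$. Then $lx=tx$, so $\eta'=t\eta$. This proves (a).

For (b), take any $\kappa\in\Lambda^+$. The covectors $df_\kappa/f_\kappa$ at two points of $M_\kappa$ have the same $G$-invariants. Invariant polynomials separate the orbits of $K\cap H$ on $\fs$, so by (a) these covectors are conjugate under $K$. A conjugating element fixes their common moment $\kappa$, and so lies in $L_\kappa$.
\end{proof}

By Mostow's decomposition \cite{Mo}, the map $(k,\xi)\mapsto k\exp(\xi)x_0$ identifies $K\times_{K\cap H}\fs$ with $X(\R)$. Thus $K$-invariant functions on $X(\R)$ are the same as $(K\cap H)$-invariant functions on $\fs$. For a smooth function $\varphi$ of this kind, put
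\[
j_P(\varphi)=(D_P\varphi)(x_0)\qquad(P\in\cP).
\]
The highest order part of $j_P$ is the restriction to $\fs$ of the symbol of $D_P$. So Lemma \ref{restr}(a), and induction on the order, give the following.

\medskip
\noindent(J) \emph{On $K$-invariant functions, every linear combination of derivatives at $x_0$ equals $j_P$ for a unique $P\in\cP$. In particular, a real analytic $K$-invariant function on $X(\R)$ is determined by the numbers $j_P(\varphi)$.}

\medskip
For $h\in\C[X]^K$ and $P\in\cP$, we may therefore define $P^h\in\cP$ by $j_{P^h}(\varphi)=j_P(h\varphi)$.

For $\lambda\in2\Lambda^+$, let $p_\lambda$ be $c(\lambda)^{-1}$ times the average of $f_\lambda$ over $K$. By (F4) and (H), the $p_\lambda$ form a basis of $\C[X]^K$. Put $Q=2\Lambda\cap\R_{\ge0}\Sigma$. By (F1), and by comparing terms of highest weight,
\begin{equation}\label{monic}
p_\lambda p_{\lambda'}\in p_{\lambda+\lambda'}+\sum_{0\ne\beta\in Q}\C\,p_{\lambda+\lambda'-\beta}.
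\end{equation}
We also put
\[
e(\lambda)=p_\lambda(x_0)=\frac{Z(\lambda)}{c(\lambda)}>0,\qquad \varphi_{\lambda+\rho}=\frac{p_\lambda}{e(\lambda)} .
\]
Below, ``generic'' means ``outside a proper Zariski closed subset of $\fa_\C$.''

\begin{thm}\label{recur}
Let $h\in\C[X]^K$. There are unique rational functions $a_\nu$ $(\nu\in\Lambda)$, almost all zero, such that
\begin{equation}\label{Ph}
P^h(z)=\sum_\nu a_\nu(z)P(z+2\nu)\qquad(P\in\cP).
\end{equation}
They have the following properties.

\noindent{\rm(a)} $a_{w\nu}(wz)=a_\nu(z)$ for $w\in W$.

\noindent{\rm(b)} For generic $z\in\rho+2\Lambda^+$,
\begin{equation}\label{pieri}
h\,\varphi_z=\sum_\nu a_\nu(z)\,\varphi_{z+2\nu}.
\end{equation}

\noindent{\rm(c)} Let $\theta$ be a facet form that is not a root form. If $\theta(\nu)<0$, then $a_\nu$ vanishes along the hyperplane $\theta(z)=k_\theta$.

\noindent{\rm(d)} Let $h=p_{2\mu}$ with $\mu\in\Lambda^+$, and write $r_\mu$ for $a_\mu$. Then $r_\mu(\lambda+\rho)=e(\lambda+2\mu)/e(\lambda)$ for all $\lambda\in2\Lambda^+$, and
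\[
r_\mu(z)\prod_{\gamma\in R^+}\frac{\GR(\gamma^\vee(z+2\mu))}{\GR(\gamma^\vee(z))}
\]
is a polynomial.
\end{thm}

\begin{proof}
Let $S$ be the finite set of $\nu\in\Lambda$ such that $2\nu$ is a weight of the $G$-module generated by $h$. For each $z\in\rho+2\Lambda^+$ we have $h\varphi_z=\sum_{\nu\in S}a^0_\nu(z)\varphi_{z+2\nu}$, for certain numbers $a^0_\nu(z)$. Here $a_\nu^0(z)=0$ if $\lambda+2\nu\notin\cC$. Applying $j_P$ gives \eqref{Ph} at these points, with $a^0_\nu$ in place of $a_\nu$.

In that identity, replace $P$ by $\prod_{\nu'\ne\nu}(P-t_{\nu'})$, and afterwards put $t_{\nu'}=P(z+2\nu')$. We find that
\begin{equation}\label{lagr}
a^0_\nu(z)\prod_{\nu'\in S,\ \nu'\ne\nu}\bigl(P(z+2\nu)-P(z+2\nu')\bigr)\quad\hbox{is a polynomial in }z .
\end{equation}
For $P(z)=(z,z)$ the product is not identically zero. So $a^0_\nu$ agrees generically with a rational function $a_\nu$, and \eqref{Ph} and (b) follow. Moreover, $a_\nu$ is regular wherever the product is nonzero for some $P$, and it equals $a_\nu^0$ at all such points of $\rho+2\Lambda^+$.

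The same manipulation applies to \eqref{Ph} itself, with any finite set $S$ containing the support of the $a_\nu$. This proves uniqueness. Part (a) follows from uniqueness, since $P^h$ is $W$-invariant.

Suppose that, for some $\nu\ne\nu'$, the points $z+2\nu$ and $z+2\nu'$ are $W$-conjugate for all $z$ on an irreducible hypersurface. Then the conjugating element is a reflection, and the hypersurface is a hyperplane parallel to its mirror. So in the situation of (c), we can choose $P$ so that the product in \eqref{lagr} does not vanish identically on the hyperplane $\theta(z)=k_\theta$. The points of $\rho+2\Lambda^+$ on this hyperplane are Zariski dense in it, and $a^0_\nu$ vanishes at all of them. This proves (c).

For (d), equation \eqref{monic} gives $a_\mu^0(z)=e(\lambda+2\mu)/e(\lambda)$. If $\nu\in S$ and $\nu\ne\mu$, then
\[
|z+2\mu|^2-|z+2\nu|^2=4(\lambda+\rho_G,\mu-\nu)+4(|\mu|^2-|\nu|^2)>0
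\]
for all $\lambda\in2\Lambda^+$. This gives the first assertion.

Now replace $S$ by the support of the $a_\nu$. This set is $W$-stable, and lies in $\mu-\R_{\ge0}\Sigma$. By \eqref{lagr}, a polar divisor of $r_\mu$ is a hyperplane on which $s_\gamma(z+2\mu)=z+2\nu$, for some $\gamma\in R^+$ and some $\nu\ne\mu$ in $S$. Then $\nu=\mu-j\gamma$, where $j=\gamma^\vee(z+2\mu)/2$ is a positive integer. Since $s_\gamma\nu=\mu-(\gamma^\vee(\mu)-j)\gamma$ also lies in $S$, we have $j\le\gamma^\vee(\mu)$. Thus
\[
\gamma^\vee(z)/2\in\{0,-1,\ldots,1-\gamma^\vee(\mu)\}.
\]
It remains to see that the pole is simple. At a general point $z$ of the hyperplane, $z+2\mu$ lies on no mirror. So we can choose $P$ to have nonzero derivative there in the direction $\gamma$, and to make all factors in \eqref{lagr} nonzero except the one belonging to $\nu$. That factor equals
\[
P(z+2\mu)-P\bigl(z+2\mu-(\gamma^\vee(z+2\mu)-2j)\gamma\bigr),
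\]
which vanishes to first order only.
\end{proof}

It follows that, for every $\nu\in\Lambda$, the quotient $e(\lambda+2\nu)/e(\lambda)$ is generically given by a nonzero rational function $r_\nu(z)$, and that
\begin{equation}\label{cocycle}
r_{\nu+\nu'}(z)=r_\nu(z)\,r_{\nu'}(z+2\nu).
\end{equation}
In terms of the $p_\lambda$, the relation \eqref{pieri} reads
\[
h\,p_\lambda=\sum_\nu b_\nu(z)\,p_{\lambda+2\nu},\qquad b_\nu=a_\nu/r_\nu .
\]
The poles of the $b_\nu$ are subject to a second restriction, of a different kind.

\begin{prop}\label{bpoles}
Every polar divisor of $b_\nu$ is a hyperplane on which, for some $\gamma\in R^+$, either $\gamma^\vee(z)$ is a positive constant or $\gamma^\vee(z+2\nu)$ is a negative constant.
\end{prop}

\begin{proof}
We may take $h=p_{2\mu}$ and $2\mu-2\nu\in Q$. Let $\delta=(2\mu-2\nu,\rho)$, and let $Q_\delta$ be the finite set of $\beta\in Q$ with $(\beta,\rho)\le\delta$. Let $F_\lambda$ be the span of the $p_{\lambda-\beta}$ with $\beta\in Q$, taken modulo the span of those with $\beta\notin Q_\delta$. Each $D_P$ acts on $F_\lambda$. By \eqref{monic}, multiplication induces maps $F_\lambda\times F_{\lambda'}\to F_{\lambda+\lambda'}$.

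Fix a basis $\mu_1,\ldots,\mu_r$ of $\Lambda$ contained in $\Lambda^+$. For $\lambda=\sum2n_i\mu_i$, put $u^\lambda=\prod p_{2\mu_i}^{n_i}$. We consider only those $\lambda$ for which all $n_i$ are large. By \eqref{monic}, the $u^{\lambda-\beta}$ with $\beta\in Q_\delta$ form a basis of $F_\lambda$. It is related to the basis $p_{\lambda-\beta}$ by a matrix that is unitriangular for the partial order defined by $Q$.

In these monomial bases, the matrix of $h\colon F_\lambda\to F_{\lambda+2\mu}$ does not depend on $\lambda$, because $h$ commutes with multiplication by monomials. Also, the matrix of $D_P$ is polynomial in $\lambda$. Indeed, $u^{-\lambda}D_Pu^\lambda$ is polynomial in $\lambda$ by the chain rule. So interpolation at finitely many fixed points $\lambda_j$, with large coordinates, gives
\[
D_Pu^\lambda=\sum_jq_j(\lambda)\,u^{\lambda-\lambda_j}D_Pu^{\lambda_j}
\]
for certain polynomials $q_j$; and each $D_Pu^{\lambda_j}$ has a fixed expansion in $F_{\lambda_j}$.

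Consider now the coefficient of $u^{\lambda+2\nu}$ in
\[
\prod_\beta\bigl(D_P-P(z+2\nu+\beta)\bigr)\Bigl[\,h\prod_\beta\bigl(D_P-P(z-\beta)\bigr)u^\lambda\Bigr],
\]
where both products run over the nonzero elements of $Q_\delta$. By the preceding paragraph, this coefficient is a polynomial in $z$. The inner product sends $u^\lambda$ to a multiple of $p_\lambda$. The outer product removes every $p_{\lambda+2\nu+\beta}$ with $\beta\ne0$. So the coefficient equals
\[
b_\nu(z)\prod_\beta\bigl(P(z)-P(z-\beta)\bigr)\bigl(P(z+2\nu)-P(z+2\nu+\beta)\bigr).
\]
Since $P$ is arbitrary, on a polar divisor of $b_\nu$ we must have $s_\gamma z=z-\beta$ or $s_\gamma(z+2\nu)=z+2\nu+\beta$, for some $\gamma\in R^+$ and some nonzero $\beta\in Q$. That is, $\gamma^\vee(z)\gamma=\beta$ or $\gamma^\vee(z+2\nu)\gamma=-\beta$.
\end{proof}

\section{The case of a wall}

Theorem \ref{recur}(c) says nothing about those facets of $\cC$ that lie in a wall of the Weyl chamber. We treat these by reduction to rank one.

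Throughout this section, $\theta$ is a facet form that is also a root form. It is then a positive multiple of $\gamma^\vee$ for some $\gamma\in\Sigma$, and $k_\theta>0$ by (F1). Choose $\kappa\in\Lambda^+$ in the relative interior of the facet, $\omega\in\Lambda^+$ with $\theta(\omega)=1$, and $x\in M_\kappa$. Write $L=L_\kappa$, $L'=[L,L]$, $Y=Y_\kappa$ and $Y'=L'x$. We define
\begin{equation}\label{kprime}
m_\theta=\dim(\fl'\cap\fp)-\dim(\fl'\cap\fp\cap\fg_x),\qquad k'_\theta=m_\theta-k_\theta ,
\end{equation}
where $\fg_x$ is the Lie algebra of the stabilizer of $x$. This stabilizer is $\tau$-stable, since $x\in Kx_0$.

\begin{lem}\label{rankone}
Put $\omega'=\gamma/\theta(\gamma)$. The orbit $Y'$ is closed in $Y$. Its coordinate ring is the direct sum of the irreducible $L'$-modules of highest weights $n\omega'$ $(n\ge0)$, the $n$th of which is generated by $f_\omega^n$. There is no nonzero $L'$-invariant vector field on $Y'$. Moreover, $k'_\theta\ge1/2$.
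\end{lem}

\begin{proof}
By (F3), the highest weights of $\C[Y]$ are the $\lambda\in\Lambda$ with $\theta(\lambda)\ge0$. Those with $\theta(\lambda)=0$ belong to units, and so are characters of $L$. On the other hand, $\gamma$ is a nonnegative combination of simple roots and is orthogonal to $\kappa$, so it lies in the span of the roots of $L$. Hence $\omega'$ is the projection of $\omega$ to that span.

By (F1), we have $V_{\lambda+\mu-j\gamma}\subset V_\lambda V_\mu$ for some $\lambda,\mu\in\Lambda^+$ and $j>0$. Grade these modules by pairing weights with $\kappa$. The top graded piece of an irreducible module is its space of $U_\kappa$-invariants. Since $(\gamma,\kappa)=0$, passing to top pieces shows that $j\gamma$ is a tail of $Y$ as well.

By Luna's slice theorem \cite{Lu}, $Y$ is an $L$-equivariant vector bundle over its closed orbit. The degree along the fibers is a linear function of the highest weight. It is nonnegative where $\theta\ge0$, so it is a multiple of $\theta$. It also vanishes on the tail $j\gamma$, so it is zero. Thus $Y$ is homogeneous. All $L'$-orbits on $Y$ are then conjugate under $L$, and so are closed. Restriction to $Y'$ is injective on each irreducible $L$-submodule of $\C[Y]$, and the description of $\C[Y']$ follows. An invariant vector field acts on the $n$th summand of $\C[Y']$ by $n$ times a constant, and the tail $j\gamma$ forces this constant to be zero.

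A real reductive Lie algebra satisfies $\dim\fp\le\frac12(\dim+\mathop{\rm rank})$, with equality when it is split. As $L'$ is split, $m_\theta\ge\frac12\dim Y'$. So it suffices to show that $k_\theta\le\frac12(\dim Y'-1)$. Now $k_\theta=(\omega',\rho_G)/(\omega',\omega')$ depends only on $Y'$, and passing to a finite cover of $Y'$ can only increase it. By the classification of spherical homogeneous spaces of rank one \cite{Akh}, the simply connected cover of $Y'$ is one of the following, once we discard the factors of $L'$ that act trivially.
\[
\begin{array}{l|c|c|c}
 &\dim Y'&k_\theta&k'_\theta\ \hbox{(split stabilizer)}\\ \hline
SL(n+1)/GL(n)&2n&n/2&n/2\\
SO(2n+1)/SO(2n)&2n&n-1/2&1/2\\
SO(2n)/SO(2n-1),\ n\ge2&2n-1&n-1&1\\
Sp(2n)/(Sp(2)\times Sp(2n-2)),\ n\ge2&4n-4&n-1/2&n-3/2\\
F_4/Spin(9)&16&11/2&5/2\\
G_2/SL(3)&6&5/2&1/2\\
Spin(7)/G_2&7&3&1
\end{array}
\]
The required inequality holds in each row.
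\end{proof}

\begin{prop}\label{wall}
There is a constant $C\ne0$ such that, for all integers $n\ge0$, and with $s=2n+k_\theta$,
\[
\lim_{t\to\infty}r_\omega(\rho+2n\omega+2t\kappa)=C\,\frac{(s+k_\theta)(s+k'_\theta)}{s(s+1)} .
\]
\end{prop}

\begin{proof}
Write $k=k_\theta$ and $m=m_\theta$. Let $c_L$ and $p^Y_\lambda$ be the analogues of $c$ and $p_\lambda$ for the $L$-variety $Y$ and the group $K\cap L$.

The probability measures on $Kx_0$ with density $f_\kappa^{2t}/Z(2t\kappa)$ are invariant under $K\cap L$, and concentrate on $M_\kappa$ as $t\to\infty$. By Lemma \ref{restr}(b), they converge to the invariant measure on $(K\cap L)x$. So $Z(\lambda+2t\kappa)/Z(2t\kappa)$ tends to $c_L(\lambda)p_\lambda^Y(x)$ for $\lambda\in2\Lambda^+$. By \eqref{cdef}, $c(\lambda+2t\kappa)/c(2t\kappa)$ tends to $c_L(\lambda)$. Hence
\begin{equation}\label{limit}
\lim_{t\to\infty}\frac{e(\lambda+2t\kappa)}{e(2t\kappa)}=p^Y_\lambda(x).
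\end{equation}

We compute the right-hand side for $\lambda=2n\omega$. Let $V\subset\R[Y]$ be the $L$-module generated by $f_\omega$, and let $v\colon Y\to V^*_\C$ be the evaluation map. By Lemma \ref{rankone}, $v$ is an embedding on $Y'$. Give $V^*$ a $(K\cap L)$-invariant inner product for which $\fl\cap\fp$ acts by symmetric operators, and extend it bilinearly. With $v_0=v(x)$, put
\[
y=\langle v,v\rangle-\langle v_0,v_0\rangle .
\]
This function is $(K\cap L)$-invariant, and its component of weight $2\omega$ is nonzero. The tails of $Y$ are sums of positive roots of $L$ that lie in $\fa$, so they are nonnegative multiples of $\gamma$. It follows, as in \eqref{monic}, that the restriction of $p^Y_{2n\omega}$ to $Y'$ is a polynomial of degree $n$ in $y$. Its leading coefficient is the $n$th power of a nonzero constant.

The linear form $\xi\mapsto\langle\xi v_0,v_0\rangle$ on $\fl'$ vanishes on $\fl'\cap\fg_x$. It is invariant under the stabilizer of $x$ in $L'$, because that stabilizer is $\tau$-stable. So it defines an invariant vector field on $Y'$, and is zero by Lemma \ref{rankone}. Thus, for $\xi\in\fl'\cap\fp$,
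\[
y(\exp(\xi)x)=\tfrac12(A\xi,\xi)+O(|\xi|^3),
\]
where $A$ is the symmetric operator on $\fl'\cap\fp$ with $(A\xi,\xi')=4\langle\xi v_0,\xi'v_0\rangle$. The rank of $A$ is $m$, which is positive.

On $(K\cap L)$-invariant functions, the Casimir operator of $\fl'$ is $\Omega'=\sum\xi_i^2$, where $(\xi_i)$ is an orthonormal basis of $\fl'\cap\fp$. It preserves $\C[y]$, and acts there by
\[
\Omega'=g_2(y)\frac{d^2}{dy^2}+g_1(y)\frac{d}{dy},\qquad g_2(y)=\sum_i(\xi_iy)^2,\quad g_1(y)=\Omega'y .
\]
At the point $\exp(\xi)x$ we have $g_2(y)=(A\xi,A\xi)+O(|\xi|^3)$. Hence $g_2(0)=0$ and $A^2=\frac12g_2'(0)A$. It follows that $g_2'(0)\ne0$ and
\[
g_1(0)=\mathop{\rm tr}A=\tfrac m2\,g_2'(0).
\]
The eigenvalue of $\Omega'$ on $p^Y_{2n\omega}$ is $(2n\omega',2n\omega'+2\rho_G)=4(\omega',\omega')\,n(n+k)$. Altogether, for some $a\ne0$,
\[
\frac{\Omega'}{4(\omega',\omega')}=y(y+a)\frac{d^2}{dy^2}+\Bigl((k+1)y+\frac{am}2\Bigr)\frac d{dy}.
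\]
The coefficients of the eigenpolynomial $\sum_{j\le n}c_jy^j$ of degree $n$ therefore satisfy
\[
(n-j)(n+j+k)\,c_j=a(j+1)(j+m/2)\,c_{j+1}.
\]
Write $(b)_n=b(b+1)\cdots(b+n-1)$. We conclude that $p^Y_{2n\omega}(x)=C_1^n(m/2)_n/(n+k)_n$, for some $C_1\neq0$. By \eqref{limit} and Theorem \ref{recur}(d), the limit in the proposition is
\[
\frac{p^Y_{2(n+1)\omega}(x)}{p^Y_{2n\omega}(x)}=C_1\frac{(n+k)(n+m/2)}{(2n+k)(2n+k+1)} .
\]
This is the stated expression, with $C=C_1/4$.
\end{proof}

\section{Evaluation of $Z(\lambda)$}

By a \emph{gamma product} we mean a finite product $g(s)=\prod_i\GR(s+k_i)^{\varepsilon_i}$, with $k_i\in\C$ and $\varepsilon_i\in\Z$, considered up to factors $ab^s$. We put $\deg g=\sum\varepsilon_i$. For example, $\GR(2s)$ is a gamma product of degree two, by the duplication formula. A gamma product has no zeros or poles when $\re s$ is large. If it has none at all, then it equals $1$.

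\begin{lem}\label{elem}
Let $g$ be a gamma product.

\noindent{\rm(a)} If $g(s+2n)/g(s)$ is a polynomial for some integer $n\ne0$, then $n\deg g\ge0$, with equality only if $g=1$.

\noindent{\rm(b)} Suppose that, for arbitrarily large integers $n$, all poles of $g(s+2n)/g(s)$ lie in $(-\infty,-2n)\cup(0,\infty)$. Suppose that the same is true with $1/g$ in place of $g$. Then $g=1$.
\end{lem}

\begin{proof}
In (a), the polynomial has degree $n\deg g$. If it is constant, then the divisor of $g$ is periodic, and so is empty.

In (b), fix $s\notin(0,\infty)$ and take $n$ large. Then $g$ is regular and nonzero at $s+2n$, so $g$ has no zero at $s$. Likewise it has no pole at $s$. Now fix $s'>0$, and take $s=s'-2n$ with $n$ large. Then $g$ is regular and nonzero at $s$, so $g$ has no pole at $s'$. Likewise it has no zero at $s'$.
\end{proof}

\begin{prop}\label{struct}
There are a finite set $\cL$ of primitive forms, all nonnegative on $\cC$, gamma products $E_\ell\ne1$ for $\ell\in\cL$, and a character $\chi$ of $\Lambda$, such that
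\begin{equation}\label{oresato}
r_\nu(z)=\chi(\nu)\prod_{\ell\in\cL}\frac{E_\ell(\ell(z+2\nu))}{E_\ell(\ell(z))}\qquad(\nu\in\Lambda).
\end{equation}
Put $E_\ell=1$ for $\ell\notin\cL$, and $n_\ell=\deg E_\ell$. Then the following hold.

\noindent{\rm(a)} If $\ell\in\cL$ is not a root form, then $n_\ell\ge1$. If $\gamma^\vee=d\ell$, with $\gamma\in R^+$ and $d>0$, then $n_\ell\ge-d$, with equality only if $E_\ell(s)=1/\GR(ds)$.

\noindent{\rm(b)} $\sum_\ell n_\ell\,\ell=0$.

\noindent{\rm(c)} If the primitive forms $\ell$ and $\ell'$ are $W$-conjugate, and each is positive somewhere on $\cC$, then $E_\ell=E_{\ell'}$.

\noindent{\rm(d)} If the facet form $\theta$ is not a root form, then $n_\theta\ge1$, with equality only if $E_\theta(s)=\GR(s+k_\theta)$.

\noindent{\rm(e)} If the facet form $\theta$ is a root form, then $E_\theta(s)=\GR(s+k_\theta)\GR(s+k'_\theta)/\GR(2s)$.
\end{prop}

\begin{proof}
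The theorem of Ore and Sato \cite[Appendix]{Sato} describes the rational solutions of \eqref{cocycle}. It gives $r_\nu(z)=\chi(\nu)F(z+2\nu)/F(z)$, where $F$ is the product of a rational function $F_0$ and finitely many factors $\GR(\ell(z)+k)^{\pm1}$, with each $\ell$ integral on $\Lambda$. By the multiplication and reflection formulas, we may take each $\ell$ to be primitive, and may prescribe its sign. We use just one form from each pair $\pm\ell$, and choose it to be positive somewhere on $\cC$.

No hypersurface is stable under a subgroup of finite index in $2\Lambda$. So, for suitable $\mu\in\Lambda^+$, the divisor of $F_0$ has no component in common with its translate by $2\mu$. A component that is not a level set of a primitive form would then produce a polar divisor of $r_\mu$ of the same kind, contrary to Theorem \ref{recur}(d). Thus $F_0$ is, up to a constant, a product of factors $(\ell(z)+k)^{\pm1}$, and these can be absorbed into the gamma factors. We obtain a formula of the shape \eqref{oresato}.

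Let $\mu\in\Lambda^+$ and $n=\ell(\mu)$. By Theorem \ref{recur}(d), the quotient $g(s+2n)/g(s)$ is a polynomial, where $g=E_\ell$ if $\ell$ is not a root form, and $g(s)=E_\ell(s)\GR(ds)$ if $\gamma^\vee=d\ell$. Lemma \ref{elem}(a) now gives (a). It also shows that $E_\ell=1$ when $\ell$ takes both signs on $\cC$.

For (b), let $\mu\in\Lambda^+$ and $t\to\infty$. By \eqref{oresato}, $r_\mu(\rho+2t\mu)$ is asymptotic to a nonzero constant times $t^{\sum n_\ell\ell(\mu)}$. But this quantity equals $e(2(t+1)\mu)/e(2t\mu)$, which tends to the maximum of $f_\mu^2$ on $Kx_0$. So the exponent is zero.

For (c), write $\ell'=\ell\circ w$. Take $h=p_{2\mu}$, where $\mu\in\Lambda^+$ is such that $n=\ell'(\mu)=\ell(w\mu)$ is large. By Theorem \ref{recur}(a),
\[
b_{w\mu}(z)=r_\mu(w^{-1}z)/r_{w\mu}(z).
\]
The linear factors on the right that are parallel to $\ell$ multiply to $g(s+2n)/g(s)$, where $s=\ell(z)$ and $g=E_{\ell'}/E_\ell$. If $\ell$ is a root form, then it is a positive multiple of a positive coroot. So in all cases, Proposition \ref{bpoles} shows that $g$ satisfies the first hypothesis of Lemma \ref{elem}(b). Interchanging $\ell$ and $\ell'$ gives the second. Thus $g=1$.

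For (d), take $h=p_{2\mu}$, where $\mu\in\Lambda^+$ and $\theta(\mu)=1$. Then $\theta^*(w_0\mu)=-1$. By Lemma \ref{dual} and Theorem \ref{recur}(c), $a_{w_0\mu}$ vanishes along $\theta^*(z)=k_\theta$. So $r_\mu(z)=a_{w_0\mu}(w_0z)$ vanishes along $\theta(z)=-k_\theta$. The polynomial $E_\theta(s+2)/E_\theta(s)$ is therefore divisible by $s+k_\theta$, and we apply Lemma \ref{elem}(a) to $E_\theta(s)/\GR(s+k_\theta)$.

For (e), we use the notation of Proposition \ref{wall}. Every $\ell\in\cL$ other than $\theta$ satisfies $\ell(\kappa)>0$. So \eqref{oresato} gives
\[
r_\omega(\rho+2n\omega+2t\kappa)\sim C'\,t^{j}\,E_\theta(s+2)/E_\theta(s)\qquad(t\to\infty),
\]
where $C'\ne0$ and $j$ do not depend on $n$. Compare this with Proposition \ref{wall}. If $g$ is the quotient of the two sides of (e), we find that $g(s+2)/g(s)$ is constant. So $g=1$ by Lemma \ref{elem}(a).
\end{proof}

Let $\Theta$ be the set of those $W$-conjugates of facet forms that are nonnegative on $\cC$, and let $\Theta_0\subset\Theta$ be the subset of root forms. To each $\theta\in\Theta$ we assign the constant $k_\theta$ (and, if $\theta\in\Theta_0$, the constant $k'_\theta$) of a facet form conjugate to it. Let $R_1^+$ be the set of positive roots whose coroots are proportional to no element of $\Theta_0$. We define
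\begin{equation}\label{Edef}
E(z)=\prod_{\theta\in\Theta}\GR(\theta(z)+k_\theta)\ \prod_{\theta\in\Theta_0}\frac{\GR(\theta(z)+k'_\theta)}{\GR(2\theta(z))}\ \prod_{\gamma\in R_1^+}\frac1{\GR(\gamma^\vee(z))}.
\end{equation}

\begin{thm}\label{eval}
The function $E$ does not depend on the choices just made, and all the constants $k_\theta$ and $k'_\theta$ are positive. After the $f_\lambda$ are rescaled by a suitable positive character of $\Lambda$, we have
\[
Z(\lambda)=c(\lambda)\,\frac{E(\lambda+\rho)}{E(\rho)}\qquad(\re\lambda\in\cC).
\]
\end{thm}

\begin{proof}
We first determine $\cL$ and the $E_\ell$. Letters in parentheses refer to the parts of Proposition \ref{struct}.

Fix $\gamma\in\Sigma$, and write $\gamma^\vee=d\ell_\gamma$, with $\ell_\gamma$ primitive and $d>0$. Let $\cL_\gamma$ be the set of $\ell\in\cL$ such that $s_\gamma\ell\notin\cL$. For such an $\ell$, part (c) shows that $s_\gamma\ell=\ell-\ell(\gamma)\gamma^\vee$ is nonpositive on $\cC$. Hence $\ell(\gamma)\ge1$, and the only root form that can lie in $\cL_\gamma$ is $\ell_\gamma$. The elements of $\cL\setminus\cL_\gamma$ are permuted by $s_\gamma$, which preserves $n_\ell$ and changes the sign of $\ell(\gamma)$. So, evaluating (b) at $\gamma$ and using (a), we get
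\begin{equation}\label{count}
\sum_{\ell\in\cL_\gamma,\ \ell\ne\ell_\gamma}n_\ell\,\ell(\gamma)=-\frac{2n_{\ell_\gamma}}d\le2 .
\end{equation}
Every term on the left is a positive integer.

If $\ell_\gamma$ is a facet form, then $n_{\ell_\gamma}=0$ by (e), so the sum in \eqref{count} is empty.

Suppose that $\ell_\gamma$ is not a facet form. Since $s_\gamma\cC\not\subset\cC$, there is a facet form $\theta$ such that $s_\gamma\theta$ is negative somewhere on $\cC$. This $\theta$ is not a root form, because $s_\gamma$ permutes the positive coroots other than $\gamma^\vee$. By (d), $\theta\in\cL$, and so $\theta\in\cL_\gamma$. The form $\theta'=-s_\gamma\theta$ is then nonnegative on $\cC$. It is conjugate to the facet form $\theta^*$, so it lies in $\cL$ by (c) and (d). Since $s_\gamma\theta'=-\theta$, it lies in $\cL_\gamma$. Also $\theta'\neq\theta$, as $\theta$ is not a root form. So equality holds in \eqref{count}, and
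\[
\cL_\gamma=\{\theta,\theta',\ell_\gamma\},\qquad n_\theta=n_{\theta'}=1,\qquad E_{\ell_\gamma}(s)=1/\GR(ds).
\]

Next, every $\ell\in\cL$ is conjugate to an element of some $\cL_\gamma$. Otherwise $W\ell\subset\cL$, and the sum of this orbit is a $W$-invariant form that is positive on the interior of $\cC$. This is impossible, because an invariant form changes sign under $z\mapsto z^*$, while $\cC^*=\cC$.

It follows that each $\ell\in\cL$ that is not a root form is conjugate to a facet form, and has $n_\ell=1$. By (c) and (d), these $\ell$ are exactly the elements of $\Theta\setminus\Theta_0$, and $E_\ell(s)=\GR(s+k_\ell)$ for them. Each positive root form $\ell$ is conjugate to some $\ell_\gamma$. So $E_\ell$ is given by (e) if $\ell\in\Theta_0$, and is $1/\GR(ds)$ otherwise. Thus \eqref{Edef} is well defined, and \eqref{oresato} becomes
\[
r_\nu(z)=\chi(\nu)\,E(z+2\nu)/E(z).
\]
Evaluating at a lattice point deep in $\cC$, we see that $\chi>0$. We replace $f_\nu$ by $\chi(\nu)^{-1/2}f_\nu$, which makes $\chi=1$.

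Now take $\lambda_0\in2\Lambda$ deep in $\cC$, and a basis $\mu_1,\ldots,\mu_r$ of $\Lambda$ contained in $\Lambda^+$. Consider
\[
\frac{Z(\lambda)}{c(\lambda)E(\lambda+\rho)},\qquad\lambda=\lambda_0+2\sum t_i\mu_i,\quad\re t_i\ge0 .
\]
This function is holomorphic, and by Theorem \ref{recur}(d) it takes the same value at all integer points. By Stirling's formula and (b), it is $O\bigl((1+|t_i|)^Ce^{C\re t_i}\bigr)$ in each variable $t_i$, when the others are held fixed. Carlson's theorem, applied to one variable at a time, shows that it is constant. So $Z(\lambda)$ is a constant multiple of $c(\lambda)E(\lambda+\rho)$ for $\re\lambda$ in the interior of $\cC$.

On $\cC$ itself, $Z$ and $c$ are continuous and positive. If we had $k_\theta\le0$ for a facet form $\theta\notin\Theta_0$, then $E(\lambda+\rho)$ would have a pole along the hyperplane $\theta(\lambda)=-2k_\theta$. This cannot happen, because $\cC$ contains a nonempty open subset of that hyperplane. The constants belonging to $\Theta_0$ were shown to be positive in Section 3. So $E(\lambda+\rho)$ is finite and nonzero for $\re\lambda\in\cC$, and $Z(0)=1$ fixes the constant.
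\end{proof}

\begin{rem}
If $\GR(s)$ is replaced by $(1-q^{-s})^{-1}$, then \eqref{Edef} takes the shape of the function $\beta$ of \cite[Theorem 7.2.1]{Sak}, in terms of which $L_X$ is a constant times $\beta(\chi)\beta(\chi^{-1})$. The facet forms play the part of the colors of $X$, and the constants $k'_\theta$ that of the virtual colors.

For $X=PGL(2)^3/PGL(2)$, the cone $\cC$ is cut out by the three triangle inequalities. The set $\Theta$ has four elements, each with $k_\theta=1/2$, and Theorem \ref{eval} is the formula of \cite{BR}.

For an example of unbounded rank that is not a symmetric space, take $X=SL(2n+1)/Sp(2n)$. Here $\Lambda^+$ consists of all dominant weights, and $W$ consists of the permutations of $z_1,\ldots,z_{2n+1}$ that preserve the parity of the indices. The facet forms are the $z_i-z_{i+1}$, each with $k_\theta=1$. So
\[
E(z)=\prod_{i<j,\ j-i\ {\rm odd}}\GR(z_i-z_j+1)\Big/\prod_{i<j,\ j-i\ {\rm even}}\GR(z_i-z_j).
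\]
\end{rem}

\section{Spherical functions and the Plancherel formula}

We now extend the functions $\varphi_z$ to all $z\in\fa_\C$. By a \emph{tube} we mean a subset of $\fa_\C$ defined by restricting $\re z$ to a bounded convex open set. We will use the following standard consequence of the maximum principle. If $q\ne0$ is a polynomial and $\varepsilon>0$, then
\begin{equation}\label{divide}
|F(z)|\le C(q,\varepsilon)\sup_{|\zeta|\le\varepsilon}|q(z+\zeta)F(z+\zeta)|
\end{equation}
for every $F$ holomorphic on the ball in question.

Let $\Omega$ be the Casimir operator of $G$. It equals $D_P$ for $P(z)=(z,z)-(\rho,\rho)$. On $K$-invariant distributions, $\Omega$ agrees with the sum of the squares of an orthonormal basis of $\fp$. We may add to this sum the squares of a basis of $\fk$, and we then obtain an elliptic operator with analytic coefficients. So $K$-invariant eigendistributions of $\Omega$ are real analytic functions.

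\begin{prop}\label{sph}
For each $z\in\fa_\C$, there is exactly one $K$-invariant smooth function $\varphi_z$ on $X(\R)$ such that $\varphi_z(x_0)=1$ and $D_P\varphi_z=P(z)\varphi_z$ for all $P\in\cP$. It is entire and $W$-invariant in $z$, and \eqref{pieri} holds wherever the $a_\nu$ are regular.

Given a tube, let $\lambda_0\in2\Lambda$ be sufficiently deep in $\cC$. Then $E(z+\lambda_0)\varphi_z(x)$, and each of its derivatives in $x$, grows at most polynomially on the tube, locally uniformly in $x$.
\end{prop}

\begin{proof}
Any such function satisfies $j_P(\varphi_z)=P(z)$. So, once existence is known, uniqueness, $W$-invariance and \eqref{pieri} all follow from (J) and \eqref{Ph}.

Write $|f|^\lambda=\prod f_{2\mu_i}^{t_i}$, with the $\mu_i$ as above. We use Bernstein's functional equation for several functions (cf.\ \cite{Sab}). It expresses a nonzero polynomial multiple of $\prod f_{2\mu_i}^{t_i}$ as a differential operator, polynomial in $t$, applied to $\prod f_{2\mu_i}^{t_i+1}$. Iterating, we continue $|f|^\lambda$ to a meromorphic family of distributions. On any tube, some nonzero polynomial multiple of this family is holomorphic, with polynomial growth in a fixed local Sobolev space.

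We have $D_P|f|^\lambda=P(z)|f|^\lambda$ on the open orbit, since this identity is polynomial in $\lambda$ and holds on $2\Lambda^+$. It holds on all of $X(\R)$ when $\re\lambda$ is deep in $\cC$, and so for all $\lambda$ by continuation. Let $\Psi_\lambda$ be the average of $|f|^\lambda$ over $K$. By elliptic estimates, the above holomorphy and growth hold for $\Psi_\lambda$ in the topology of $C^\infty(X(\R))$.

Put $\varphi_z=\Psi_\lambda/Z(\lambda)$, with $Z$ continued by Theorem \ref{eval}. This is meromorphic in $z$, and $j_P(\varphi_z)=P(z)$. If it had a polar divisor, then its leading coefficient at a general point of that divisor would be a nonzero $K$-invariant eigenfunction annihilated by every $j_P$. This contradicts (J). So $\varphi_z$ is entire.

Finally, Theorem \ref{eval} shows that $Z(\lambda+\lambda_0)/Z(\lambda)$ is rational. So $E(z+\lambda_0)\varphi_z$ is a rational multiple of $\Psi_\lambda/c(\lambda+\lambda_0)$. It is holomorphic on a slightly larger tube, on which $1/c(\lambda+\lambda_0)$ has polynomial growth. The estimate now follows from \eqref{divide}.
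\end{proof}

We put
\[
\Delta(z)=E(z)E(-z).
\]
By Theorem \ref{eval}, $\Delta$ is holomorphic near $i\fa$. It equals $|E|^2$ on $i\fa$, and is positive almost everywhere there. The next lemma will allow us to move the contour of integration.

\begin{lem}\label{shift}
The function $\Delta$ is $W$-invariant. For $h\in\C[X]^K$, the functions $J_\nu=a_\nu\Delta$ satisfy
\begin{equation}\label{adj}
J_\nu(-z-2\nu)=J_\nu(z).
\end{equation}
Moreover, $J_\nu$ is holomorphic on the tube over a neighborhood of the segment from $0$ to $-2\nu$.
\end{lem}

\begin{proof}
We have $E_{\ell^*}=E_\ell$ for $\ell\in\cL$. For root forms this holds because $\ell^*$ is conjugate to $\ell$, and for the others it follows from Lemma \ref{dual}. Let $w\in W$. By Proposition \ref{struct}(c), either $w\ell\in\cL$ and $E_{w\ell}=E_\ell$, or else $-w\ell\in\cL$ and $E_{-w\ell}=E_{\ell^*}=E_\ell$. So $\Delta$ is $W$-invariant.

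For $z\in\rho+2\Lambda^+$, put $n(z)=I(\varphi_z\varphi_{z^*})$, with $I$ as in Lemma \ref{dual}. This is nonzero, because the $K$-fixed lines of dual modules pair nontrivially. For generic $z$, we compute $I(h\varphi_z\varphi_{(z+2\nu)^*})$ in two ways, by applying \eqref{pieri} to either factor. Using Theorem \ref{recur}(a) with $w=w_0$, we get
\begin{equation}\label{norm}
a_\nu(z)\,n(z+2\nu)=a_{-\nu^*}\bigl((z+2\nu)^*\bigr)\,n(z)=a_\nu(-z-2\nu)\,n(z).
\end{equation}
For $h=p_{2\mu}$ and $\nu=\mu$, this reads
\[
\frac{n(z+2\mu)}{n(z)}=\frac{r_\mu(-z-2\mu)}{r_\mu(z)}=\frac{\Delta(z)}{\Delta(z+2\mu)} .
\]
As $\Lambda^+$ generates $\Lambda$, the outer equality holds generically for every $\mu\in\Lambda$. Substituting it into \eqref{norm} gives \eqref{adj}.

For the last assertion, we write
\begin{equation}\label{Jb}
J_\nu(z)=b_\nu(z)\,E(z+2\nu)\,E(-z).
\end{equation}
The polar divisors form a locally finite family of real hyperplanes, each a level set of a root form or of an element of $\pm\cL$. Suppose that one of these meets the segment. Choose the sign of its form $\ell$ so that $\ell(\nu)\ge0$. Then, on this hyperplane,
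\[
\ell(z)\le0\le\ell(z+2\nu).
\]
One of the two conjugate forms $\ell$ and $-\ell^*$ is nonnegative on $\cC$. Since $J_{w\nu}(wz)=J_\nu(z)$, we may suppose that $\ell$ is. Then $b_\nu$ has no pole along the hyperplane, by Proposition \ref{bpoles}. Neither do the other two factors in \eqref{Jb}, because $E_\ell(s)$ is regular for $s\ge0$ by Theorem \ref{eval}. This is a contradiction.
\end{proof}

Fix a $G(\R)$-invariant measure $dx$ on $X(\R)$. For $\psi\in C_c^\infty(X(\R))^K$, put
\[
\widehat\psi(z)=\int_{X(\R)}\psi(x)\,\varphi_{-z}(x)\,dx .
\]

\begin{thm}\label{planch}
For a suitable normalization of the Lebesgue measure $dz$ on $i\fa$, we have
\[
\psi(x)=\int_{i\fa}\widehat\psi(z)\,\varphi_z(x)\,E(z)E(-z)\,dz
\]
for all $\psi\in C_c^\infty(X(\R))^K$, with $E$ as in \eqref{Edef}. The map $\psi\mapsto\widehat\psi$ extends to a unitary isomorphism
\[
L^2(X(\R))^K\ \longrightarrow\ L^2\bigl(i\fa,\,E(z)E(-z)\,dz\bigr)^W .
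\]
\end{thm}

\begin{proof}
Let $\cT\psi(x)$ denote the integral, for some choice of $dz$. The transform of $\Omega\psi$ is $((z,z)-(\rho,\rho))\widehat\psi(z)$. So Proposition \ref{sph} shows that, on any given tube and for $\lambda_0$ deep enough, $E(-z+\lambda_0)\widehat\psi(z)$ decreases rapidly, with bounds that are continuous in $\psi$.

Both $\Delta$ and $J_\nu$ are rational multiples of $E(z+\lambda_0)E(-z+\lambda_0)$. By Proposition \ref{sph}, Lemma \ref{shift} and \eqref{divide}, all integrands below therefore decrease rapidly on the tubes where we use them. In particular, $\cT\psi$ is smooth and $K$-invariant, it depends continuously on $\psi$, and $\cT$ commutes with $\Omega$.

Let $h\in\C[X]^K$. By \eqref{pieri}, the transform of $h\psi$ is $\sum_\nu a_\nu(-z)\widehat\psi(z-2\nu)$. We use \eqref{adj}, then move the contours by Lemma \ref{shift}, and finally apply \eqref{pieri} again:
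\begin{align*}
\cT(h\psi)(x)&=\sum_\nu\int_{i\fa}J_\nu(-z)\,\widehat\psi(z-2\nu)\,\varphi_z(x)\,dz\\
&=\sum_\nu\int_{-2\nu+i\fa}J_\nu(z)\,\widehat\psi(z)\,\varphi_{z+2\nu}(x)\,dz\\
&=\sum_\nu\int_{i\fa}J_\nu(z)\,\widehat\psi(z)\,\varphi_{z+2\nu}(x)\,dz=h(x)\,\cT\psi(x).
\end{align*}
Polynomials are dense in $C^\infty(X(\R))$. Averaging over $K$, we see that $\cT(h\psi)=h\,\cT\psi$ for every smooth $K$-invariant function $h$. Thus $\cT$ is multiplication by a smooth $K$-invariant function $g$.

By uniqueness, $\overline{\varphi_z}=\varphi_{\bar z}$. Hence
\begin{equation}\label{pars}
\int_{X(\R)}g\,|\psi|^2\,dx=\int_{i\fa}|\widehat\psi(z)|^2\,\Delta(z)\,dz .
\end{equation}
This shows that $g\ge0$, and that $g$ is not identically zero. Since $\cT$ commutes with $\Omega$, we have $\Omega g=0$ and $\Omega(g^2)=0$. So $\sum(\xi_ig)^2=0$ for an orthonormal basis $(\xi_i)$ of $\fp$, and $g$ is a positive constant. We normalize $dz$ so that $g=1$. This gives the inversion formula, and \eqref{pars} shows that the transform is an isometry.

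It remains to prove surjectivity. The operator $\Omega$ is essentially self-adjoint on $C_c^\infty(X(\R))^K$, since it agrees there with the Nelson Laplacian of the representation $L^2(X(\R))$; cf.\ \cite{Po}. Our isometry therefore carries bounded functions of $\Omega$ to the corresponding multiplication operators. So its image, and the orthogonal complement of its image, are stable under multiplication by the Gaussian $e^{(z,z)}$.

Let $F$ lie in this complement. Then
\[
\int_{i\fa}F(z)\,e^{(z,z)}\,\varphi_z(x)\,\Delta(z)\,dz=0\qquad(x\in X(\R)).
\]
Applying $j_P$, we find that $F(z)e^{(z,z)}\Delta(z)$ is orthogonal to every $P\in\cP$. As this function is $W$-invariant, all of its moments vanish. Its Fourier transform is entire, and so is zero. Hence $F=0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Akh} D. Ahiezer, Equivariant completions of homogeneous algebraic varieties by homogeneous divisors, Ann. Global Anal. Geom. 1 (1983) 49--78.

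\bibitem{AB} V. Alexeev, M. Brion, Moduli of affine schemes with reductive group action, J. Algebraic Geom. 14 (2005) 83--117.

\bibitem{BZSV} D. Ben-Zvi, Y. Sakellaridis, A. Venkatesh, Relative Langlands duality, arXiv:2409.04677.

\bibitem{BR} J. Bernstein, A. Reznikov, Estimates of automorphic functions, Mosc. Math. J. 4 (2004) 19--37.

\bibitem{BLYZ} M. Bj\"orklund, D. Liu, J. Yu, G. Zhang, Fourier positivity for spherical functions I: split tori and spherical principal series, arXiv:2606.07286.

\bibitem{Br} M. Brion, Vers une g\'en\'eralisation des espaces sym\'etriques, J. Algebra 134 (1990) 115--143.

\bibitem{BLV} M. Brion, D. Luna, Th. Vust, Espaces homog\`enes sph\'eriques, Invent. Math. 84 (1986) 617--632.

\bibitem{Ch} I. Cherednik, Inverse Harish-Chandra transform and difference operators, Internat. Math. Res. Notices (1997) 733--750.

\bibitem{DKKS} P. Delorme, F. Knop, B. Kr\"otz, H. Schlichtkrull, Plancherel theory for real spherical spaces: construction of the Bernstein morphisms, J. Amer. Math. Soc. 34 (2021) 815--908.

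\bibitem{DF} J. Ditlevsen, J. Frahm, Construction and analysis of symmetry breaking operators for the pair $(GL(n+1,\R),GL(n,\R))$, arXiv:2403.14267.

\bibitem{HS} G. Heckman, H. Schlichtkrull, Harmonic Analysis and Special Functions on Symmetric Spaces, Academic Press, 1994.

\bibitem{Hel} S. Helgason, Groups and Geometric Analysis, Academic Press, 1984.

\bibitem{IS1} T. Ishii, E. Stade, Archimedean zeta integrals on $GL_n\times GL_m$ and $SO_{2n+1}\times GL_m$, Manuscripta Math. 141 (2013) 485--536.

\bibitem{IS2} T. Ishii, E. Stade, Archimedean zeta integrals on $SO_{2n}\times GL_n$ and $Sp_{2n}\times GL_n$, arXiv:2610.36489.

\bibitem{KN} G. Kempf, L. Ness, The length of vectors in representation spaces, Lecture Notes in Math. 732, Springer, 1979, 233--243.

\bibitem{Kn1} F. Knop, The asymptotic behavior of invariant collective motion, Invent. Math. 116 (1994) 309--328.

\bibitem{Kn2} F. Knop, A Harish-Chandra homomorphism for reductive group actions, Ann. of Math. 140 (1994) 253--288.

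\bibitem{Kn3} F. Knop, Construction of commuting difference operators for multiplicity free spaces, Selecta Math. 6 (2000) 443--470.

\bibitem{KR} B. Kostant, S. Rallis, Orbits and representations associated with symmetric spaces, Amer. J. Math. 93 (1971) 753--809.

\bibitem{KS} J. Kuit, E. Sayag, The most continuous part of the Plancherel decomposition for a real spherical space, arXiv:2202.02119.

\bibitem{Lu} D. Luna, Slices \'etales, M\'em. Soc. Math. France 33 (1973) 81--105.

\bibitem{Mo} G. D. Mostow, Self-adjoint groups, Ann. of Math. 62 (1955) 44--55; Some new decomposition theorems for semi-simple groups, Mem. Amer. Math. Soc. 14 (1955) 31--54.

\bibitem{Po} N. S. Poulsen, On $C^\infty$-vectors and intertwining bilinear forms for representations of Lie groups, J. Funct. Anal. 9 (1972) 87--120.

\bibitem{Ro} J. Rosenberg, A quick proof of Harish-Chandra's Plancherel theorem for spherical functions on a semisimple Lie group, Proc. Amer. Math. Soc. 63 (1977) 143--149.

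\bibitem{Sab} C. Sabbah, Proximit\'e \'evanescente II, Compositio Math. 64 (1987) 213--241.

\bibitem{Sak} Y. Sakellaridis, Spherical functions on spherical varieties, Amer. J. Math. 135 (2013) 1291--1381.

\bibitem{SV} Y. Sakellaridis, A. Venkatesh, Periods and harmonic analysis on spherical varieties, Ast\'erisque 396 (2017).

\bibitem{Sato} M. Sato, Theory of prehomogeneous vector spaces (algebraic part), notes by T. Shintani, translated by M. Muro, Nagoya Math. J. 120 (1990) 1--34.

\bibitem{St} E. Stade, Mellin transforms of $GL(n,\R)$ Whittaker functions, Amer. J. Math. 123 (2001) 121--161.

\bibitem{ST} E. Stade, T. Trinh, Recurrence relations for Mellin transforms of $GL(n,\R)$ Whittaker functions, J. Funct. Anal. 280 (2021).

\bibitem{Vr} L. Vretare, Elementary spherical functions on symmetric spaces, Math. Scand. 39 (1976) 343--358.

\end{thebibliography}

\end{document}
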